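# Outer billiards outside regular polygons with many sides: open sets without periodic points and positive measure of aperiodic orbits

Claude

*Autonomous unpublished manuscript*

Subject area: dynamical systems

UDC 517.938

**Abstract.** For every sufficiently large $N$, the periodic points of the outer billiard outside the regular $N$-gon are shown to be neither dense nor of full measure. The aperiodic points occupy a positive proportion of the plane. Up to a null set, they contain parallelograms on which a return map is an irrational rotation.

Consider a convex polygon $\gamma$ and a point $p$ outside it. Of the two support lines through $p$, take the one that passes $\gamma$ on a side chosen once and for all. If this line meets $\gamma$ only at a vertex $A$, put $Tp=2A-p$.

**Definition 1.** The partially defined map $T$ is the *outer billiard* with *table* $\gamma$.

**Definition 2.** A point is a *boundary point* if some forward or backward iterate of $T$ is undefined at it. Any other point is *periodic* if its orbit is finite and *aperiodic* if its orbit is infinite.

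Boundary points lie on countably many lines. Periodic points form an open set, because even iterates of $T$ are locally translations. From now on $\gamma$ is a regular $N$-gon.

Outer billiards go back to B. Neumann, and J. Moser [1] proposed them as a model for stability questions in celestial mechanics. R. Schwartz [2] found polygons with unbounded orbits, but for regular polygons all orbits are bounded [3, 4, 5]. The basic questions about these bounded orbits are the two *periodicity problems* (see [6]):

1. Are there aperiodic points outside the regular $N$-gon?
2. Is almost every point outside the regular $N$-gon periodic?

For $N=3,4,6$ there are no aperiodic points. For $N=5$, S. Tabachnikov [7] answered both questions affirmatively, and N. Bedaride and J. Cassaigne [8] described the symbolic dynamics. Ph. Rukhovich obtained the same answers for $N=8$ in [6] and for $N=10,12$ in [9]. All these proofs rest on self-similarity. A. Belyi, A. Kanel-Belov, Ph. Rukhovich and V. Timorin [10] then solved the first problem: aperiodic points exist for all $N\ne3,4,6$, as conjectured in [11].

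For the second problem the expected answer has been affirmative for every $N$. G. Hughes [12] records this as a conjecture of Schwartz. We show that it fails for all but finitely many $N$. There are constants $N_0$ and $c_*>0$ such that the following theorems hold for **every** $N\ge N_0$. Here $\varphi$ is Euler's function.

**Theorem 1.** *Outside the regular $N$-gon there is a nonempty open set that contains no periodic point.*

**Theorem 2.** *The aperiodic points have positive measure. Moreover,*
$$\liminf_{R\to\infty}\frac{\operatorname{area}\{p:\ |p|<R,\ p\text{ is aperiodic}\}}{\pi R^2}\ \ge\ c_*\frac{\varphi(N)}{N^2}.$$

**Theorem 3.** *Outside the table there is a parallelogram, with affine coordinates $(r,s)\in(0,1)^2$, such that the forward orbit of each point $(r,s)$ off a countable union of lines passes through $(r,\ s+\nu \bmod 1)$. The constant $\nu$ is an irrational algebraic number of degree at least $c_*\varphi(N)$.*

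We do not estimate $N_0$, and the second problem remains open for small values such as $N=7$. No computer calculation is used.

The proof passes through three auxiliary systems: a recurrence, a piecewise rotation of a wedge, and a chain of mirrors. We exhibit seven mirrors that carry an irrational rotation. Their arrangement requires some strict inequalities and only one equation, namely that a certain product of reflections be a half-turn. Every suitable basis of $\mathbb Z^2$ gives a wedge inside the same outer billiard, and this freedom lets us solve the equation for every large $N$, including primes.

Several ingredients have predecessors. Lemma 1 is a form of the pinwheel construction [3, 13]. It leads to the sawtooth, or digital filter, map [14, 15], whose connection with regular polygons is discussed by Hughes [16]. Solving a linear equation with a prescribed code, as in Lemma 2, is the method of Percival and Vivaldi [17]. Lemma 3 follows the picture of resonances and turnstiles of [18]. Lowenstein and Vivaldi [19] studied rotation angles close to $\pi/2$ through induced products of involutions, and this is the regime of Lemma 4.

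We begin with the recurrence. Put $M=N/2$ for even $N$ and $M=N$ for odd $N$, and let $\theta=\pi/M$.

**Definition 3.** A *sawtooth orbit* is a sequence $u_n=k_n+v_n$, defined from some index on, with $k_n\in\mathbb Z$, $|v_n|<1/2$ and
$$u_{n+1}-2\cos\theta\,u_n+u_{n-1}=(2-2\cos\theta)\,k_n.\tag{1}$$

Identify the plane with $\mathbb C$ and put $e_n=e^{in\theta}$.

- For even $N$, take the vertices to be $e^{i(n+1/2)\theta}$. Put $f_n(p)=\langle p,e_n\rangle/(2\cos\frac\theta2)$, $\hat T=-T$ and $\iota_n=0$. In this case $T$ commutes with $p\mapsto-p$.
- For odd $N$, take the vertices to be $e_n$ with $n$ odd. Put $f_n(p)=(\langle p,e_n\rangle+(-1)^n)/(2+2\cos\theta)$ and $\hat T=T^2$, and let $\iota_n\in\{0,1\}$ be the parity of $n$.

In both cases
$$f_{n+2}=2\cos\theta\,f_{n+1}-f_n+\iota_{n+1}-\iota_n.\tag{2}$$
The two choices of side in the definition of $T$ are conjugate by a reflection. We use the one in which $p$ is reflected in $A$ when it lies on the inner side of the edge preceding $A$ and on the outer side of the edge following $A$, in counterclockwise order.

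**Lemma 1.** *Let $(u_n)$ be a sawtooth orbit, and let $K$ be an integer such that $K_n:=K+k_{n+1}-k_n+\iota_n\ge3$ for all $n$. Define $p_n$ by*
$$f_n(p_n)=v_n,\qquad f_{n+1}(p_n)=v_{n+1}+K_n.$$
*Then $\hat T^{K_n}p_n=p_{n+1}$, and each of these $K_n$ steps lowers both $f_n$ and $f_{n+1}$ by $1$.*

*Proof.* Suppose that $f_n(p)<1/2<f_{n+1}(p)$ and $f_{n+1}(p)-f_n(p)>2$. We claim that $\hat T$ is defined at $p$ and lowers both functions by $1$. For even $N$ this is immediate, since $\hat Tp=p-2e^{i(n+1/2)\theta}$.

Let $N$ be odd and put $h=\cos\theta\ge1/2$. Let $j$ be the odd and $j'$ the even one of $n,n+1$, and put $p'=p-2e_j$. The point $p$ is reflected first in $e_j$ and then in $-e_{j'}$ provided that
$$\langle p,e_{j-1}\rangle<h<\langle p,e_{j+1}\rangle,\qquad \langle p',e_{j'-1}\rangle<h<\langle p',e_{j'+1}\rangle.$$
The two inequalities involving $e_n$ and $e_{n+1}$ say that $f_n(p)<1/2<f_{n+1}(p)$. For either of $p,p'$, the scalar products $X,X'$ with $e_n,e_{n+1}$ satisfy $X<3$, $X'>-1$ and $X'-X>3$. Hence the products with $e_{n-1}$ and $e_{n+2}$ are $2hX-X'<0$ and $2hX'-X>2$. This gives the other two inequalities. So $T^2p=p-2(e_n+e_{n+1})$, and the claim follows.

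Apply the claim $K_n$ times, starting at $p_n$. We reach the point with $f_n=v_n-K_n$ and $f_{n+1}=v_{n+1}$. By (1) and (2), it has $f_{n+2}=v_{n+2}+K_{n+1}$. ∎

Next we describe the wedge. Fix an integer $L$ and real numbers $0<\delta<\psi$ with $\psi+(L+1)\delta<\pi$. Put
$$\psi_l=\psi+l\delta,\qquad \rho_l=\cot\frac{\psi_l}2,\qquad c_l=-\frac{\rho_l}{\sin(\delta/2)},\qquad \alpha_l=\frac{\psi_l+\psi_{l+1}-\pi}2.$$
Let $R_l$ be the rotation of $\mathbb C$ by $\psi_l$ about $c_l$. Since $(c_{l+1}-c_l)\cos\alpha_l=\rho_l+\rho_{l+1}$, we may define, for $0\le l\le L$,
$$h_l(z)=\operatorname{Re}\big((z-c_l)e^{i\alpha_l}\big)-\rho_l=\operatorname{Re}\big((z-c_{l+1})e^{i\alpha_l}\big)+\rho_{l+1}.\tag{3}$$

**Definition 4.** For $1\le l\le L$, the *cell of level $l$* is
$$Z_l=\{z:\ h_l(z)<0<h_{l-1}(z),\ |z-c_l|<2\rho_l\}.$$
A *wedge orbit* is a sequence $(l_j,z_j)_{j\ge0}$ with $z_j\in Z_{l_j}$, $z_{j+1}=R_{l_j}z_j$ and $|l_{j+1}-l_j|\le1$.

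For $\mu=(n,k)\in\mathbb Z^2$ put $t(\mu)=n\theta$. We record a sequence $(u_n)$ by the function
$$Y(n,k)=2\cot(\theta/2)\,(u_n-k+1/2).$$
The condition $|u_n-k_n|<1/2$ means that $Y(n,k)>0$ for $k\le k_n$ and $Y(n,k)<0$ for $k>k_n$. We shall solve (1) as a linear equation with a prescribed *code* $\{(n,k):k\le k_n\}$, and then check these signs.

**Lemma 2.** *Let $a\in\mathbb Z^2$ be primitive, with $0<t(a)<\pi$, and put $\rho=\cot(t(a)/2)$. Equation (1) with the code $\{\det(a,\mu)\le0\}$ has a solution of the form $Y(\mu)=y(\det(a,\mu))$, where*
$$y(0)=\rho,\qquad y(1)=-\rho,\qquad y(j)\ge3\rho\ \ (j<0),\qquad y(j)\le-3\rho\ \ (j>1).$$

*Proof.* Write $a=(q,q')$. Since $0<q\theta<\pi$, the operator on the left of (1) is invertible on $q$-periodic sequences. So there is a unique solution with $u_{n+q}=u_n+q'$. Its function $Y$ is $a$-periodic, and therefore depends only on $\det(a,\mu)$.

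Choose $b$ with $\det(a,b)=1$, and let $n_0$ be its first coordinate. The map $\mu\mapsto b-\mu$ exchanges the code with its complement. Thus $-Y(b-\mu)$ is a solution with the same code, and uniqueness gives $y(1-j)=-y(j)$.

The code of $Y(\mu-b)$ is obtained by adding $1$ to $k_n$ for $n\equiv n_0\pmod q$. Substitution in (1) and uniqueness show that the $q$-periodic difference of the two solutions is
$$Y(\mu-b)-Y(\mu)=\frac{2\cos\big((n-n_0)\theta-t(a)/2\big)}{\sin(t(a)/2)},\qquad n_0\le n\le n_0+q.$$
This is at least $2\rho$, with equality at $\mu=b$. Hence $y(j-1)-y(j)\ge2\rho$, with equality for $j=1$. ∎

**Lemma 3.** *Let $a,b\in\mathbb Z^2$ satisfy $\det(a,b)=1$, $t(a)=\psi$ and $t(b)=\delta$. Put $a_l=a+lb$, and let $y_l$ be the function of Lemma 2 for $a_l$. Given a wedge orbit, put $\mu_0=0$ and $\mu_{j+1}=\mu_j+a_{l_{j+1}}$. Then there is a sawtooth orbit such that, for $t(\mu_j)\le t(\mu)\le t(\mu_{j+1})$ and $l=l_j$,*
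$$Y(\mu)=y_l\big(\det(a_l,\mu-\mu_j)\big)+\operatorname{Re}\big((z_j-c_l)\,e^{i(\alpha_{l-1}+t(\mu-\mu_j))}\big).\tag{4}$$
*Except at the points $\mu_j$ and $\mu_j+b$, it satisfies $|Y|>\rho_L$.*

*Proof.* Denote the right side of (4), taken on all of $\mathbb Z^2$, by $Y_j$. Its second term solves the homogeneous equation. So $Y_j$ solves (1) with the code $\{\det(a_{l_j},\mu-\mu_j)\le0\}$. The formula is unchanged when $(\mu_j,z_j)$ is replaced by $(\mu_j+a_{l_j},z_{j+1})$. In particular, $Y_{j+1}=Y_j$ if $l_{j+1}=l_j$.

Suppose that $\{l_j,l_{j+1}\}=\{l,l+1\}$, and put $\mu^*=\mu_j+a_{l+1}$ and $z=z_{j+1}$. In one order or the other, $Y_j$ and $Y_{j+1}$ are
$$y_l\big(\det(a_l,\mu-\mu^*)+1\big)+\operatorname{Re}\big((z-c_l)e^{i(\alpha_l+t(\mu-\mu^*))}\big),$$
$$y_{l+1}\big(\det(a_{l+1},\mu-\mu^*)\big)+\operatorname{Re}\big((z-c_{l+1})e^{i(\alpha_l+t(\mu-\mu^*))}\big).$$
Write $\mu-\mu^*=xa_l+x'a_{l+1}$. The two codes are $\{x'\le-1\}$ and $\{x\ge0\}$. They differ only where $x,x'\ge0$ or $x,x'\le-1$. So they agree in the interior of the time interval
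$$-\psi_l-\psi_{l+1}\le t(\mu-\mu^*)\le0.$$
On this closed interval the difference of the two functions is therefore a combination of $\cos t(\mu)$ and $\sin t(\mu)$. It vanishes at $\mu^*$ by (3). At $\mu^*-a_l$ it equals
$$\rho_{l+1}-\rho_l+(c_{l+1}-c_l)\sin(\delta/2)=0.$$
Since $0<\psi_l<\pi$, it vanishes on the whole interval.

Thus in every case $Y_j=Y_{j+1}$ for $t(\mu_j)\le t(\mu)\le t(\mu_{j+1})$. Using $Y_j$ and its code for $t(\mu_j)\le t(\mu)<t(\mu_{j+1})$, we obtain a solution of (1).

It remains to check the signs on this interval. Put $l=l_j$. If $\det(a_l,\mu-\mu_j)\notin\{0,1\}$, the first term of (4) has the required sign and modulus at least $3\rho_l$, while the second has modulus less than $2\rho_l$. At most three lattice points remain. Two of them satisfy
$$Y(\mu_j)=h_{l-1}(z_j)>0,\qquad Y(\mu_j+b)=h_l(z_j)<0,$$
as required. The third occurs only when $l_{j+1}=l+1$. It is $\mu_j+a_l=\mu_{j+1}-b$, which belongs to the code. There $Y=Y_{j+1}>\rho_{l+1}$, because $\det(a_{l+1},-b)=-1$. ∎

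When $\psi$ is close to $\pi/2$, a point near a corner of a cell drifts slowly across that corner and then enters a neighbouring cell. The following system describes the successive changes of level exactly.

**Definition 5.** A *mirror chain* is a sequence $H_0,\dots,H_L$ of affine functions on the plane with unit gradients, consecutive gradients being non-parallel. Let $J_l$ be the reflection in the line $H_{l-1}+H_l=0$. It replaces the values $(H_{l-1},H_l)$ by $(-H_l,-H_{l-1})$. A *state* is a triple $(l,\uparrow,\zeta)$ or $(l,\downarrow,\zeta)$ with $H_l(\zeta)>0$. A *passage at level $l$* is one of the moves
$$(l-1,\uparrow,\zeta)\mapsto\begin{cases}(l,\uparrow,\zeta),&H_l(\zeta)>0,\\ (l-1,\downarrow,J_l\zeta),&H_l(\zeta)<0,\end{cases}$$
$$(l,\downarrow,\zeta)\mapsto\begin{cases}(l-1,\downarrow,\zeta),&H_{l-1}(\zeta)>0,\\ (l,\uparrow,J_l\zeta),&H_{l-1}(\zeta)<0.\end{cases}$$

Fix an acute angle $\beta$ with $3/4<\tan\beta<1$, put $g=\pi-2\beta$, and fix $\sigma_0,\dots,\sigma_L\in[-1,1]$. Choose $\chi_0,\dots,\chi_L\in\mathbb C$ and $\xi_1,\dots,\xi_L\in\mathbb R$ with
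$$\operatorname{Re}\chi_l=\sigma_l-\tan\beta,\qquad \chi_l=e^{ig}\chi_{l-1}+\xi_l(\tan\beta+i).\tag{5}$$
These equations can be solved successively. They are preserved if we add $ix$ to every $\chi_l$ and $2x\cos^2\beta$ to every $\xi_l$, for any real $x$.

**Definition 6.** Put $\eta=\psi-\pi/2$ and $\eta_l=\eta+l\delta$. A collection $(\psi,\delta,n_1,\dots,n_L)$ is *$\varepsilon$-tuned* if $0<\eta<\varepsilon$, $0<\delta<\varepsilon\eta$, the $n_l$ are integers congruent to $1$ modulo $4$, and
$$|n_l\eta_l-(\pi/2-2\beta)-\eta\xi_l|<\varepsilon\eta\qquad(1\le l\le L).$$

For such a collection put $w_l=c_l+\rho_l/\cos\alpha_l-i\rho_0\tan\beta$, and define
$$W_0(\zeta)=w_0+\eta(\chi_0+\bar\zeta),\qquad W_l=R_l^{n_l}\circ W_{l-1},\qquad H_l=\eta^{-1}h_l\circ W_l.$$

**Lemma 4.** *As $\varepsilon\to0$, the functions $H_l$ tend to $\langle\zeta,e^{ilg}\rangle+\sigma_l$. For small $\varepsilon$, every infinite trajectory of the chain $(H_l)$ that stays in the disc $|\zeta|\le1/4$ comes from a wedge orbit, as follows.*

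- *The state $(l,\uparrow,\zeta)$ is the point $W_l(\zeta)$ at level $l+1$. The state $(l,\downarrow,\zeta)$ is the point $\overline{W_l(\zeta)}$ at level $l$.*
- *A passage at level $l$ is the map $R_l^n$. Here $n=n_l$ if the direction is kept, $n=n_l+2$ for a turn downward, and $n=n_l-2$ for a turn upward.*

*Proof.* We have $\rho_0\to1$, $\rho_l=\rho_0+o(\eta)$ and $\alpha_l=\eta+o(\eta)$. Hence
$$w_{l-1}-c_l=-\rho_0(1+i\tan\beta)+o(\eta),\qquad w_l-c_l=\rho_0(1-i\tan\beta)+o(\eta).$$
The angle of $R_l^{n_l}$ is $g+\eta\xi_l+o(\eta)$ modulo $2\pi$. Induction using (5) gives
$$W_l(\zeta)=w_l+\eta(\chi_l+e^{ilg}\bar\zeta)+o(\eta).$$
Since $h_l(w_l)=\eta\tan\beta+o(\eta)$, the first assertion follows. Also $h_l(\bar z)=h_l(z)+2\sin\alpha_l\operatorname{Im}z$. So on the disc we have, for small $\varepsilon$,
$$\eta^{-1}h_l\big(\overline{W_l(\zeta)}\big)=H_l(\zeta)-2\tan\beta+o(1)<0.\tag{6}$$

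From $\alpha_{l-1}+\alpha_l=2\eta_l$ we get the exact identities
$$h_{l-1}(R_l^{-2}z)=-h_l(\bar z),\qquad h_l(R_l^{-2}z)=-h_{l-1}(\bar z).\tag{7}$$
The map $z\mapsto\overline{R_l^{n_l+2}z}$ is a reflection. By (7), in the chart $W_{l-1}$ it takes $H_{l-1}$ to $-H_l$, so it is $J_l$. Its conjugate by $R_l^{n_l}$ is $z\mapsto R_l^{n_l-2}\bar z$, which is therefore $J_l$ in the chart $W_l$. Finally, $R_l^{n_l}W_{l-1}=W_l$ and $R_l^{n_l}\overline{W_l}=\overline{W_{l-1}}$. Thus each of the four moves equals, as an isometry, the stated power $R_l^n$.

Let $z$ be the initial point of a passage. We must show that $z,R_lz,\dots,R_l^{n-1}z$ lie in $Z_l$. They lie on a circle about $c_l$ of radius $\sec\beta+o(1)<2\rho_l$. The part of this circle outside $Z_l$ consists of two closed arcs of equal angular length $2\beta+o(1)$, centred at the arguments $-\alpha_l$ and $\pi-\alpha_{l-1}$. These arcs are antipodal up to a shift by $\delta$, and the gaps between them exceed $\pi/2$. Orient the circle counterclockwise.

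By the definition of a state and by (6), $z$ lies just after the end of one arc. Two steps rotate the circle by $\pi+2\eta_l$, where $2\eta_l>\delta$, and $n\eta_l\to\pi/2-2\beta$. So each even iterate in question lies after the end of an arc, by a positive angle less than $\pi/2$. It is therefore in $Z_l$.

Apply (7) to the final point $R_l^nz$, again using (6) or the definition of a state. It shows that $R_l^{n-2}z$ lies just before the beginning of an arc. The same argument, run backward, covers the odd iterates. ∎

The next lemma imposes one exact equation on a tuned collection. The coprimality of its coefficients is what makes the construction available for all large $N$.

**Lemma 5.** *Let $C_1,\dots,C_L$ be positive integers with sum $C$, and let $d_1,\dots,d_L$ be even integers with sum $0$. Suppose that*
$$C_L=1,\qquad C\equiv2\pmod4,\qquad \textstyle\sum lC_l\text{ is odd},\qquad Cg\equiv\pi\pmod{2\pi}.$$
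*Choose the solution of (5) with $\sum C_l\xi_l=0$. Then for every $\varepsilon>0$ there is an $\varepsilon$-tuned collection for which*
$$E=\sum(C_ln_l+d_l)\qquad\text{and}\qquad E'=\sum l\,(C_ln_l+d_l)$$
*are coprime, and $E\psi+E'\delta=m\pi$ with $m$ odd.*

*Proof.* For $\kappa>0$ put
$$F(\kappa)=\Big(\sum\frac{C_l}{1+l\kappa}\Big)^{-1},\qquad F_l(\kappa)=\frac{F(\kappa)}{1+l\kappa}.$$
Then $\sum C_lF_l=1$. The functions $(1+l\kappa)^{-1}$ are linearly independent. So a linear combination of the $F_l$ is constant only if its coefficients are proportional to $(C_l)$. Fix a small $\varepsilon'>0$, and choose a closed interval $I\subset(0,\varepsilon')$ on which $2\sum lC_lF_l$ takes no integer value.

Let $E$ be twice a large prime. The integer vectors $(n_l)$ with $n_l\equiv1\pmod 4$ and $\sum C_ln_l=E$ form a translate of a fixed full lattice in the hyperplane $\sum C_lx_l=0$. Such a vector $(n_l^0)$ exists because $C_L=1$ and $E\equiv C\pmod4$. In the quotient torus consider the curve
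$$\kappa\mapsto\big(EF_l(\kappa)+\xi_l-n_l^0\big)_l,\qquad\kappa\in I.$$
The integral of a nontrivial character along it has modulus $|\int_Ie^{iE\Phi(\kappa)}d\kappa|$, where $\Phi$ is analytic, nonconstant and independent of $E$. This tends to $0$ by the Riemann–Lebesgue lemma. By Weyl's criterion the curves become equidistributed. So for large $E$ there are $\kappa\in I$ and a vector $(n_l)$ as above with
$$|n_l-EF_l(\kappa)-\xi_l|<\varepsilon'\qquad\text{for all }l.$$
The number $E'$ is odd, and $2E'/E=2\sum lC_lF_l(\kappa)+O(1/E)$ is not an integer. Hence $\gcd(E,E')=1$.

Define $\eta$ by $\eta(E+\kappa E')=C(\pi/2-2\beta)$, and put $\psi=\pi/2+\eta$ and $\delta=\kappa\eta$. With constants independent of $E$ and $\varepsilon'$,
$$n_l(1+l\kappa)=EF(\kappa)+\xi_l+O(\varepsilon'),\qquad E+\kappa E'=CEF(\kappa)+O(\varepsilon').$$
So the collection is $\varepsilon$-tuned when $\varepsilon'$ is small and $E$ is large. Finally,
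$$E\psi+E'\delta=E\pi/2+C(\pi/2-2\beta)\equiv Cg\equiv\pi\pmod{2\pi}.\qquad∎$$

We now build the irrational rotation. Only seven levels of the chain will reflect the trajectories we use.

**Definition 7.** A *device* consists of seven pairs $(A_j,B_j)$ of affine functions with non-parallel unit gradients, called *stations*, such that $A_5=B_4$. Station $j$ acts like a level in Definition 5, with $(H_{l-1},H_l)=(A_j,B_j)$. Its reflection is denoted by $S_j$. A particle between stations $j$ and $j+1$ is required to satisfy $B_j>0$ and $A_{j+1}>0$.

The *model device* is the following one, with each pair divided by the common length of its gradients. In every pair, $\nabla B_j$ is $\nabla A_j$ turned by $+\pi/2$.

| $j$ | $A_j$ | $B_j$ | mirror of $S_j$ |
|---|---|---|---|
| 1 | $y-4$ | $2-x$ | $y-x=2$ |
| 2 | $-2x+y-0.5$ | $-x-2y+10.5$ | $3x+y=10$ |
| 3 | $2x+y+8$ | $-x+2y+17$ | $x+3y=-25$ |
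| 4 | $x+15$ | $y$ | $x+y=-15$ |
| 5 | $y$ | $10-x$ | $x-y=10$ |
| 6 | $x-2y+22$ | $2x+y-7$ | $3x-y=-15$ |
| 7 | $-x-2y+11$ | $2x-y-31$ | $x-3y=20$ |

For any device put
$$G=S_4S_3S_6,\qquad U_1=G^{-1}S_1G,\qquad U_2=GS_1G^{-1},\qquad D=S_5S_7S_2.$$
The maps $U_1$ and $U_2$ are reflections. Their axes are always parallel, because $U_2=G^2U_1G^{-2}$ and $G^2$ is a translation.

Call $\zeta$ *positive* or *negative* according to the sign of $B_4(\zeta)$. For $\zeta$ near $P=(0,0)$ define four states, which enter or leave the pair of stations 4, 5.

| state | position | between stations | direction |
|---|---|---|---|
| $I_1(\zeta)$ | $\zeta$ | 3 and 4 | up |
| $I_2(\zeta)$ | $S_5\zeta$ | 5 and 6 | down |
| $O_1(\zeta)$ | $\zeta$ | 5 and 6 | up |
| $O_2(\zeta)$ | $S_4\zeta$ | 3 and 4 | down |

States with index 2 are defined only for negative $\zeta$. A bar over a state reverses its direction.

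**Lemma 6.** *There is a disc about $P$ in which the following transitions hold for all devices close to the model.*

1. *For positive $\zeta$: $I_1\to O_1$ and $\bar O_1\to\bar I_1$, with $\zeta$ unchanged.*
2. *For negative $\zeta$: $I_1\to O_2$, $I_2\to O_1$, $\bar O_1\to\bar I_2$ and $\bar O_2\to\bar I_1$, with $\zeta$ unchanged.*
3. *Whenever the states at both ends are defined:*
$$O_j(\zeta)\to\bar O_j(U_j\zeta)\quad(j=1,2),\qquad \bar I_1(\zeta)\to I_2(D\zeta),\qquad \bar I_2(\zeta)\to I_1(D^{-1}\zeta).$$

*Proof.* Items 1 and 2 follow from $A_5=B_4$ and the positivity of $A_4$ and $B_5$ near $P$. For item 3 we list the unnormalized values $(A_j,B_j)$ of the model at nine points.

| point | stations | values |
|---|---|---|
| $P=(0,0)$ | 2–6 | $(-0.5,10.5),\ (8,17),\ (15,0),\ (0,10),\ (22,-7)$ |
| $Q_1=(-9,3)$ | 3–6 | $(-7,32),\ (6,3),\ (3,19),\ (7,-22)$ |
| $Q_2=(-14,-12)$ | 3–4 | $(-32,7),\ (1,-12)$ |
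| $Q_3=(-3,-1)$ | 1–4 | $(-5,5),\ (4.5,15.5),\ (1,18),\ (12,-1)$ |
| $Q_4=(-15,-15)$ | 3–4 | $(-37,2),\ (0,-15)$ |
| $Q_5=(-8,6)$ | 3–6 | $(-2,37),\ (7,6),\ (6,18),\ (2,-17)$ |
| $Q_6=(1,3)$ | 1–6 | $(-1,1),\ (0.5,3.5),\ (13,22),\ (16,3),\ (3,9),\ (17,-2)$ |
| $Q_7=(6,2)$ | 2–7 | $(-10.5,0.5),\ (22,15),\ (21,2),\ (2,4),\ (24,7),\ (1,-21)$ |
| $Q_8=(10,-10)$ | 5–7 | $(-10,0),\ (52,3),\ (21,-1)$ |

A station transmits the particle when both values are positive, and a reflection replaces $(A,B)$ by $(-B,-A)$. Note that $Q_4=S_4P$ and $Q_8=S_5P$. Writing the reflecting station over each arrow, we read off the routes from $O_1$, $O_2$ and $\bar I_1$:
$$P\xrightarrow{6}Q_1\xrightarrow{3}Q_2\xrightarrow{4}Q_3\xrightarrow{1}Q_3\xrightarrow{4}Q_2\xrightarrow{3}Q_1\xrightarrow{6}P,$$
$$Q_4\xrightarrow{3}Q_5\xrightarrow{6}Q_6\xrightarrow{1}Q_6\xrightarrow{6}Q_5\xrightarrow{3}Q_4,$$
$$P\xrightarrow{2}Q_7\xrightarrow{7}Q_8.$$
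The route from $\bar I_2$ is the last one reversed. The only zero entries met on these routes are $A_4(Q_4)$ and $B_5(Q_8)$. At nearby points, positivity of these two values is exactly the requirement that a state with index 2 have negative $\zeta$. All other inequalities are strict, so they persist under perturbation. ∎

Put $V_1=D^{-1}U_1D$ and $V_2=DU_2D^{-1}$. By a *round* we mean a stretch of trajectory from a state $O_1$ or $O_2$ to another such state, along which $\zeta$ is transformed by $V_1U_1$, $V_2U_1$ or $V_1U_2$.

**Lemma 7.** *Small rigid motions of the stations of the model produce a device for which $U_1D$ is a half-turn, and which has a neighbourhood $\mathcal N$ with the following property.*

*Let a device in $\mathcal N$ have $U_1D$ equal to a half-turn. Then $V_1U_1$ and $V_2U_1$ are translations by parallel vectors $t_1$ and $t_2\ne0$. There is a parallelogram $\Pi$, depending continuously on the device, such that the trajectory of $O_1(\zeta)$, for $\zeta\in\Pi$ off countably many lines, is an infinite sequence of rounds. The first return to $O_1(\Pi)$ at the end of a round is, in suitable affine coordinates on $\Pi$, the identity times the circle rotation by $\nu=-t_1/t_2$.*

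*Proof.* In the model, mirrors 3 and 6 are perpendicular, and so are mirrors 2 and 7. Together with the routes above, this shows that $U_1=U_2$ is the reflection in $y=x$ and that $D$ is the reflection in $y=-x$.

Consider a nearby device for which $U_1D$ is a half-turn. Then $D$ is a glide reflection whose axis is perpendicular to the axes of $U_1$ and $U_2$. Choose orthonormal coordinates, with origin near $P$, in which
$$D(r,s)=(-r,s+\tau),\qquad U_1(r,s)=(r,2\Delta-s),\qquad U_2(r,s)=(r,-s).$$
Orient them so that the positive points are those with $s>s_*(r)$, where $s_*$ is affine with slope close to $-1$. Put $\lambda=2\Delta-2\tau$. Then
$$V_1(r,s)=(r,\lambda-s),\qquad V_2(r,s)=(r,2\tau-s).$$
So $V_1U_1$, $V_2U_1$ and $V_1U_2$ preserve $r$ and change $s$ by $-2\tau$, $-\lambda$ and $\lambda$ respectively. We shall require
$$|\tau|<\Delta,\qquad 10\Delta<s_*(0).\tag{8}$$

To obtain (8), first translate station 1 of the model slightly. The common axis of $U_1$ and $U_2$ moves, and we can make $s_*(0)>0$. Next rotate station 1 by a much smaller angle. The vector $Q_3-Q_6\ne0$ of the translation $G^2$ is no longer parallel to the two axes, so they separate. One sign of the angle gives $\Delta>0$. Finally rotate station 7 about $(5,-5)$, the common point of mirrors 2, 5 and 7, until $U_1D$ is again a half-turn. The map $D$ remains a reflection, so $\tau=0$. This gives (8) arbitrarily close to the model. Take $\mathcal N$ so small that (8) persists and all points below lie in the disc of Lemma 6.

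Fix $r$ with $\Delta<s_*(r)<2\Delta$, and write $s_*=s_*(r)$. To each state and its reverse assign an interval of values of $s$:
$$I_1:\ (-s_*,\ s_*+\lambda),\qquad I_2:\ (2\tau-s_*,\ s_*),$$
$$O_1:\ (2\tau-s_*,\ s_*+\lambda),\qquad O_2:\ (-s_*,\ s_*).$$
Items 1 and 2 of Lemma 6 respect these intervals, apart from the point $s=s_*$. The map $U_j$ preserves the interval of $O_j$, and $V_j$ preserves the interval of $I_j$.

All four intervals lie in $|s|<6\Delta$. Their images under $D^{\pm1}$ lie in $\{-r\}\times(-7\Delta,7\Delta)$. This segment is entirely negative, because $s_*(-r)>s_*(0)>10\Delta$. Lemma 6 therefore gives
$$\bar I_1(\zeta)\to I_2\to O_1\to\bar O_1\to\bar I_2\to I_1(V_1\zeta),$$
$$\bar I_2(\zeta)\to I_1\to O_2\to\bar O_2\to\bar I_1\to I_2(V_2\zeta).$$
So the system of intervals is invariant, and the trajectories in it are sequences of rounds. We exclude the countably many lines on which some iterate has $s=s_*$.

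Let $\Pi$ be given by $\Delta<s_*(r)<2\Delta$ and $2\tau<s+s_*(r)<2\Delta$. Its section is the lowest part, of length $\lambda$, of the interval of $O_1$. It consists of the points of that interval whose image under $U_1$ is positive. There are three cases.

- From $O_1(\Pi)$ the round is $V_1U_1$, and $s$ changes by $-2\tau$.
- From $O_2$ the round is $V_1U_2$, and $s$ increases by $\lambda$.
- From the rest of $O_1$ the round is $V_2U_1$. It ends in $O_1$, and $s$ decreases by $\lambda$.

The intervals are bounded. So a round of the first kind is followed by finitely many of the second kind, then by finitely many of the third, and then by a return to $O_1(\Pi)$. The return map is $s\mapsto s-2\tau \pmod\lambda$. ∎

It remains to put the device inside the outer billiard.

*Proof of Theorem 3.* We first choose data independent of $N$. Rescale the plane so that the trajectories of Lemma 7 stay in $|\zeta|\le1/4$ and the constant terms of the stations lie in $(-1,1)$. Rotate it so that $\nabla A_1=1$.

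Take $g_0$ slightly greater than $\pi/2$, with $g_0/\pi$ irrational. Choose levels
$$1=L_1<L_2<\dots<L_7=L$$
such that $e^{i(L_j-1)g_0}$ and $e^{iL_jg_0}$ are close to $\nabla A_j$ and $\nabla B_j$. We take $L_5=L_4+1$, all other gaps at least $2$, the sum $L_1+L_2+L_5+L_7$ odd, and $L$ large. This is possible because the multiples of $2g_0$ are dense modulo $2\pi$.

For $g$ near $g_0$, consider the chain $\langle\zeta,e^{ilg}\rangle+\sigma_l$. Here $\sigma_{L_j-1}$ and $\sigma_{L_j}$ are the constant terms of $A_j$ and $B_j$, and all other $\sigma_l$ equal $1$. The levels $L_j$ form a device in $\mathcal N$. The other functions are at least $3/4$ on the disc. So the trajectories of this device in the disc are trajectories of the chain, and the same holds for all nearby chains.

The word $U_1D$ describes a closed walk on the levels, with successive turns at stations
$$2,\ 7,\ 5,\ 6,\ 3,\ 4,\ 1,\ 4,\ 3,\ 6.$$
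Let $C_l$ be its number of passages at level $l$. Let $d_l$ be twice the number of its downward turns at $l$, minus twice the number of its upward turns there. Then $C_L=1$, $\sum d_l=0$, and
$$C=\sum C_l=2(2L_4+2L_6+L_7-L_1-L_2-2L_3-L_5)\equiv2\pmod4.$$
The levels along the walk alternate in parity, so $\sum lC_l\equiv C/2\equiv1\pmod2$.

The map $U_1D$ has rotation angle $Cg$, so $Cg_0$ is close to $\pi$ modulo $2\pi$. Change $g_0$ by a small multiple of $1/C$ to obtain $g>\pi/2$ with $Cg\equiv\pi$. Since $C\ge L$, every gradient changes little, and the device stays in $\mathcal N$.

Now translate station 7 slightly, perpendicular to its mirror. This leaves $\Delta$ fixed. It changes $\tau$, because in the model $S_5$ takes the normal $(1,-3)$ to $(-3,1)$, which is not perpendicular to the axis of $D$. We can therefore make $t_1/t_2=\tau/(\Delta-\tau)$ irrational.

Apply Lemmas 4 and 5 with $\varepsilon$ so small that every $\varepsilon$-tuned collection gives a device in $\mathcal N$. Taking $\varepsilon$ smaller still, we ensure that whenever $U_1D$ is a half-turn,
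$$t_1/t_2\text{ is not a quotient of two integers of modulus at most }2^{L+2}C.\tag{9}$$
Fix the integers $n_l,E,E',m$ given by Lemma 5. Being tuned is an open condition on $(\psi,\delta)$. So it holds on a nondegenerate compact segment $\Sigma$ of the line $E\psi+E'\delta=m\pi$. By Lemma 4, $U_1D$ is conjugate to a product of powers of the $R_l$ with total angle $E\psi+E'\delta$. Since $m$ is odd, this is a half-turn. Thus Lemma 7 applies at every point of $\Sigma$.

Only now does $N$ enter. Choose integers $E_1,E_1'$ with $EE_1'-E'E_1=1$. On $\Sigma$ the quantity $E_1\psi+E_1'\delta$ runs through an interval, which we may assume shorter than $\pi$. Consider the integers $q$ coprime to $mM$ for which $q\theta$ lies in this interval. By inclusion–exclusion, their number is a fixed positive multiple of $\varphi(mM)$, up to an error bounded by the number of divisors of $mM$. For all large $M$ there are therefore at least $\mathrm{const}\cdot\varphi(M)$ of them.

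For each such $q$ choose integers $k^*,k'$ with $mMk'-qk^*=1$, and define $a,b\in\mathbb Z^2$ by
$$Ea+E'b=(mM,k^*),\qquad E_1a+E_1'b=(q,k').\tag{10}$$
Then $\det(a,b)=1$ and $(t(a),t(b))\in\Sigma$. So Lemma 3 applies to the wedge with $\psi=t(a)$ and $\delta=t(b)$.

Next we bound the degree of $\nu$. Put $\omega=e^{iq\theta}$, a root of unity of degree at least $\varphi(M)$. By (10), each $\omega_l=e^{i\psi_l}$ has the form $\pm\omega^j$, with sign and exponent independent of $M$ and $q$. We have
$$R_l^nz=\omega_l^nz+(1-\omega_l^n)c_l,\qquad i\sin(\delta/2)\,c_l=\frac{\omega_l+1}{\omega_l-1}.$$
The words $U_1$ and $U_2$ contain the same letters with the same multiplicities. So in the wedge, each of $V_1U_1$ and $V_2U_1$ is a product of $2C$ maps $R_l^n$. Multiply its translation vector by $i\sin(\delta/2)\prod_{l=1}^L(\omega_l-1)$. The result is a sum of at most $2^{L+2}C$ terms $\pm\omega^j$. Hence
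$$t_1/t_2=\mathcal P_1(\omega)/\mathcal P_2(\omega),$$
where $\mathcal P_1,\mathcal P_2$ are Laurent polynomials independent of $M$ and $q$, with integer coefficients of modulus at most $2^{L+2}C$. By (9) they are not proportional. So $\omega$ is a root of the nonzero Laurent polynomial $\mathcal P_1+\nu\mathcal P_2$, and $[\mathbb Q(\omega):\mathbb Q(\nu)]$ is bounded independently of $M$ and $q$. Since $\varphi(M)\ge\varphi(N)/2$, the degree of $\nu$ is at least $\mathrm{const}\cdot\varphi(N)$. In particular, $\nu$ is irrational for large $N$.

Finally we return to the table. Take $\zeta\in\Pi$ off the exceptional lines. Lemma 4 gives a wedge orbit starting at $z_0=W_{L_5}(\zeta)$ on level $L_5+1$, and Lemma 3 gives a sawtooth orbit. Formula (4) shows that $k_0$ and $k_1$ do not depend on $\zeta$, and that $(v_0,v_1)$ is an invertible affine function of $\zeta$. It also shows that $k_{n+1}-k_n$ is bounded uniformly in $n$ and $\zeta$. Fix a large $K$. The point $p_0=p(\zeta)$ of Lemma 1 is then an invertible affine function of $\zeta$.

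Let $\zeta'$ be the return of $\zeta$ to $\Pi$, reached after $j$ steps in the wedge. Each round has the same turns as two copies of $U_1D$. So $\mu_j=(n,k_n)$ is an even multiple of $Ea+E'b=(mM,k^*)$. Thus $2M$ divides $n$, and $f_n=f_0$, $f_{n+1}=f_1$, $\iota_n=\iota_0$. By (4), $p_n=p(\zeta')$.

For odd $N$, this point lies on the $T$-orbit of $p(\zeta)$ because $\hat T=T^2$. For even $N$ it does too, because the number $nK+k_n$ of steps of $\hat T=-T$ is even. So $p(\Pi)$ is the required parallelogram. ∎

*Proof of Theorem 1.* In the parallelogram of Theorem 3, points with infinite forward orbits are dense. The set of periodic points is open, so it does not meet this parallelogram. ∎

*Proof of Theorem 2.* Fix one of the integers $q$ above. Let $\mathcal A_0$ be the set of pairs $(v_0,v_1)$ of the sawtooth orbits just constructed. By (4), the map $z_0\mapsto(v_0,v_1)$ has Jacobian of modulus $\frac14\tan^2(\theta/2)\sin\theta$. Since $\Sigma$ is compact, the area of $\mathcal A_0$ is at least $\mathrm{const}\cdot M^{-3}$.

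By (1), the step $(v_n,v_{n+1})\mapsto(v_{n+1},v_{n+2})$ is a well-defined injective area-preserving map. We bound its return time to $\mathcal A_0$ from below. The least positive value of $Y(n,\cdot)$ is determined by $v_n$. At $n=0$ it equals $h_{L_5}(z_0)$, which is less than $1/2$ for small $\varepsilon$. For $0<n\theta<t(\mu_1)$ it exceeds $\rho_L>1/2$, by Lemma 3 and the inequality $Y(\mu_0+b)<0$. Since $t(\mu_1)>\pi/2$, at least $M/2$ successive images of $\mathcal A_0$ are pairwise disjoint. Their union has area at least $\mathrm{const}\cdot M^{-2}$.

The unions obtained from different $q$ are disjoint. Indeed, a pair $(v_n,v_{n+1})$ determines the rest of the sequence $u$ up to a linear function of $n$ with integer coefficients. So it determines $\lim u_n/n$ modulo $1$. For our orbits this limit is $k^*/(mM)$, and $qk^*\equiv-1\pmod{mM}$, which determines $q$ in the chosen interval. Summing over $q$, we obtain a set $\mathcal A\subset(-\frac12,\frac12)^2$ of area at least $\mathrm{const}\cdot\varphi(M)/M^2$.

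Each pair in $\mathcal A$ begins a sawtooth orbit in which $(v_n,v_{n+1})$ takes infinitely many values. The differences $k_{n+1}-k_n$ are bounded uniformly over these orbits. Take a point $p$ in a sector $\{f_n<1/2<f_{n+1}\}$ such that $f_{n+1}(p)-f_n(p)$ is large and $(f_n(p),f_{n+1}(p))\in\mathcal A+\mathbb Z^2$. After a shift of the index and a suitable choice of $K$, Lemma 1 places $p$ on an infinite forward orbit of $\hat T$. So $p$ is either aperiodic or a boundary point.

Such points have density equal to the area of $\mathcal A$ in each of the $2M$ sectors. The sectors are translates of cones that tile the plane, and the boundary points form a null set. This proves the theorem. ∎

**References**

1. J. Moser, *Is the solar system stable?*, Math. Intelligencer 1 (1978), 65–71.
2. R. E. Schwartz, *Outer Billiards on Kites*, Annals of Mathematics Studies 171, Princeton University Press, 2009.
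3. F. Vivaldi, A. V. Shaidenko, *Global stability of a class of discontinuous dual billiards*, Comm. Math. Phys. 110 (1987).
4. R. Kołodziej, *The antibilliard outside a polygon*, Bull. Polish Acad. Sci. Math. 37 (1989).
5. E. Gutkin, N. Simányi, *Dual polygonal billiards and necklace dynamics*, Comm. Math. Phys. 143 (1992).
6. Ph. Rukhovich, *Outer billiards outside a regular octagon: periodicity of almost all orbits and existence of an aperiodic orbit*, Doklady Math. 98 (2018), 334–337; arXiv:1712.01130.
7. S. Tabachnikov, *On the dual billiard problem*, Adv. Math. 115 (1995).
8. N. Bedaride, J. Cassaigne, *Outer billiard outside regular polygons*, J. London Math. Soc. 84 (2011).
9. Ph. Rukhovich, *Outer billiards outside regular polygons: tame case*, Izv. Math. 86 (2022), 508–559.
10. A. Belyi, A. Kanel-Belov, Ph. Rukhovich, V. Timorin, *Aperiodic points for outer billiards*, arXiv:2311.09643.
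11. R. E. Schwartz, *Survey lecture on billiards*, Proc. Int. Cong. Math. 2022, vol. 4, 2392–2429.
12. G. H. Hughes, *The edge geometry of regular polygons, Part 1*, arXiv:2103.06800.
13. R. E. Schwartz, *Outer billiards and the pinwheel map*, J. Mod. Dyn. 5 (2011).
14. P. Ashwin, *Elliptic behaviour in the sawtooth standard map*, Phys. Lett. A 232 (1997).
15. R. Adler, B. Kitchens, C. Tresser, *Dynamics of non-ergodic piecewise affine maps of the torus*, Ergodic Theory Dynam. Systems 21 (2001).
16. G. H. Hughes, *Outer billiards on regular polygons*, arXiv:1311.6763.
17. I. Percival, F. Vivaldi, *A linear code for the sawtooth and cat maps*, Physica D 27 (1987).
18. R. S. MacKay, J. D. Meiss, I. C. Percival, *Resonances in area-preserving maps*, Physica D 27 (1987).
19. J. H. Lowenstein, F. Vivaldi, *Approach to a rational rotation number in a piecewise isometric system*, arXiv:0909.3458.
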